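# Sato–Tate theorem for families in the optimal range of Hecke operators

Claude

*Autonomous unpublished manuscript*

**Abstract.** Let $G$ be a simple adjoint group over a totally real field with discrete series at infinity. Let $\mathcal F$ be the family of its discrete automorphic representations of given weight and principal level. Shin and Templier showed that the trace of a Hecke operator on $\mathcal F$ is governed by the Plancherel measure when its degree is a small power of either the weight or the level. We prove this, with a power saving, for all Hecke operators of degree up to $|\mathcal F|^{2-\epsilon}$. The weight and the level may vary together, and the weight may lie on walls. In this generality the exponent $2$ cannot be increased.

## 1. Introduction

Applications of an equidistribution theorem for automorphic families depend on how fast the test function may grow with the family. For holomorphic forms on $\mathrm{GL}(2)$, the Eichler–Selberg formula evaluates the average of the $n$-th Hecke eigenvalue over $\mathcal F$ for $n$ almost as large as $|\mathcal F|^2$ ([Se], [CDF]). Shin and Templier [ST] treated general reductive groups in a much shorter range, and raised the problem of optimizing their exponents. We show that the classical range holds for every simple adjoint group with discrete series.

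### 1.1. Families and Hecke operators

Let $G$ be an absolutely simple adjoint group over a totally real field $F$, such that $G(F_\infty)$ has a compact maximal torus. Write $r$, $h$ and $d=r(h+1)$ for its rank, Coxeter number and dimension. Every group with trivial center considered in [ST] is a product of Weil restrictions of such groups.

Fix an open compact subgroup $K=\prod K_v$ of $G(\mathbb A_F^\infty)$ and a lattice in $\operatorname{Lie}G$ whose completion is $K$-stable. For an ideal $\mathfrak n$ of norm $N$, let $K(\mathfrak n)$ be the kernel of the action of $K$ on this lattice modulo $\mathfrak n$. Let $\xi$ be an irreducible algebraic representation of $G(F_\infty)$. As in [ST, §9.2], the family $\mathcal F=\mathcal F(\mathfrak n,\xi)$ counts a discrete automorphic representation $\pi$ with multiplicity
$$a_{\mathcal F}(\pi)=(-1)^{q(G)}\,m_{\rm disc}(\pi)\,\chi_{\rm EP}(\pi_\infty\otimes\xi)\,\dim(\pi^\infty)^{K(\mathfrak n)} .$$
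Here $2q(G)$ is the dimension of the symmetric space, and $\chi_{\rm EP}$ is the Euler characteristic of relative Lie algebra cohomology. The multiplicities are nonnegative if $\xi$ has regular highest weight or if $G(F_\infty)$ is compact.

The identity term of the trace formula predicts that $|\mathcal F|=\sum a_{\mathcal F}(\pi)$ is close to
$$V=c_K\,[K:K(\mathfrak n)]\dim\xi\ \asymp\ N^d\dim\xi,$$
where $c_K>0$ is the absolute value of the Euler–Poincaré volume at level $K$. For a spherical Hecke function $\phi$ away from $\mathfrak n$, put
$$\hat\mu_{\mathcal F}(\hat\phi)=\frac1V\sum_\pi a_{\mathcal F}(\pi)\hat\phi(\pi).$$
The integral of $\hat\phi$ against the Plancherel measure is $\phi(1)$.

Let $S_1$ be any finite set of finite places $v\nmid\mathfrak n$ at which $K_v$ is hyperspecial. Let $\lambda=(\lambda_v)_{v\in S_1}$ be dominant cocharacters of the maximal split tori. Write $\tau_\lambda$ for the characteristic function of $\prod K_v\lambda_v(\varpi_v)K_v$, and set
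$$X=\prod_{v\in S_1}q_v^{\langle\rho,\lambda_v\rangle}.$$
The degree of $\tau_\lambda$ is $\|\tau_\lambda\|_2^2$. It lies between $X^2$ and $O_\epsilon(X^{2+\epsilon})$.

### 1.2. Error bounds in the Plancherel theorem

For a bounded Hecke function of complexity $\kappa$ at $p$, Theorem 1.3 of [ST] gives the error $O(p^{A+B\kappa}N^{-C})$ when $\xi$ is fixed. When $N$ is fixed and $p$ is large it gives $O(p^{A+B\kappa}m(\xi)^{-C})$. Here $m(\xi)$ is the smallest value of the infinitesimal character of $\xi$ on a positive coroot. To state our result, put
$$\delta=\frac1{h+1},\qquad \mathcal E(x)=x^\delta+x .$$

**Theorem 1.1.** *For all $\mathfrak n$, $\xi$, $\lambda$ and $\epsilon>0$,*
$$\frac{|\hat\mu_{\mathcal F}(\hat\tau_\lambda)-\tau_\lambda(1)|}{\|\tau_\lambda\|_2}\ \ll\ (XN)^\epsilon\,\mathcal E\!\left(\frac XV\right).\tag{1.1}$$
*The left side is also $\ll (XN)^\epsilon X\,(N\,m(\xi))^{-C}$, where $2C$ is the smallest codimension of a proper connected centralizer occurring in the trace formula (2.1). The implied constants depend only on $G$, $K$, the lattice and $\epsilon$.*

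Taking $\lambda=0$ shows that $|\mathcal F|\sim V$ as $V\to\infty$. Hence (1.1) saves a power of $|\mathcal F|$ whenever $\deg\tau_\lambda\le|\mathcal F|^{2-\epsilon}$. The second bound shows that one may take $A=0$ and $B=2+\epsilon$ in [ST], when $\kappa$ is measured by $\langle\rho,\lambda\rangle$.

The trivial representation shows that the range is optimal.

**Proposition 1.2.** *Let $\xi$ be trivial.*

1. *Suppose that $G(F_\infty)$ is compact. For every $\eta>0$, the left side of (1.1) is unbounded on the pairs $(\mathfrak n,\lambda)$ with $X\le V^{1+\eta}$.*
2. *For every $G$ and $\mathfrak n$, there are $\lambda$ with $X$ arbitrarily large for which the left side of (1.1) is $\gg X/V$.*

We do not claim that $\delta$ is optimal. For regular $\xi$ a longer range is plausible, but it would require cancellation among the geometric terms, which we do not obtain.

### 1.3. Sato–Tate theorem for families

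Theorem 1.1 of [ST] asks the prime to grow more slowly than every power of the level or weight. For each moment of the Satake parameters we obtain an explicit polynomial range.

**Corollary 1.3.** *Let $v\nmid\mathfrak n$ be a place where $K_v$ is hyperspecial.*

1. *If $\phi$ is a linear combination of functions $\tau_\mu$ at $v$ with $\langle\rho,\mu\rangle\le\kappa$, then*
$$\hat\mu_{\mathcal F}(\hat\phi)-\phi(1)\ll_\epsilon\|\phi\|_2\,(q_v^\kappa N)^\epsilon\,\mathcal E(q_v^\kappa/V).$$
2. *Let $G$ be an inner form of a split group. Let $\psi$ be a character of $\widehat G$ whose weights satisfy $\langle\rho,\mu\rangle\le\kappa$. If $q_v\to\infty$ and $q_v^\kappa\le V^{1-\epsilon}$, then the average of $\psi$ over the Satake parameters of $\mathcal F$ at $v$ tends to its Sato–Tate integral.*
3. *If $a_{\mathcal F}\ge0$ and $S_1=\{v\}$, then*
$$\sum_\pi a_{\mathcal F}(\pi)\frac{|\hat\tau_\lambda(\pi)|^2}{\deg\tau_\lambda}\ll_\epsilon (XN)^\epsilon\,(V+\deg\tau_\lambda).$$

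### 1.4. Related work

The theorem of [ST] was extended to a single discrete series in the weight aspect by Dalal [Da], and to holomorphic Siegel forms in the level aspect by Kim, Wakatsuki and Yamauchi [KWY]. These results have the same form of polynomial dependence on the Hecke operator as [ST].

For spherical Maass forms of fixed level on split groups, Finis and Matz [FM], following Matz and Templier [MT], obtained an error proportional to the degree; see also [FL]. They save at most one power of the spectral radius. This gives the range $X<|\mathcal F|^{1/n}$, where $n$ is the dimension of the symmetric space. The second bound of Theorem 1.1 is the analogue of their result, and (1.1) goes further.

On $\mathrm{GL}(2)$, Petrow [Pe] and Jung and Sardari [JS] pass beyond the classical range by using the Petersson formula. Corollary 1.3(3) is a density estimate of the type proposed by Sarnak and Xue [SX], here uniform in the weight. For the level aspect on $\mathrm{SL}_n$, see Assing and Blomer [AB].

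### 1.5. Outline of proofs

We start from Arthur's trace formula, as [ST] does, and bound the terms in absolute value. The proof has three steps.

First, let a stable class have a centralizer with root system $\Psi$, and put $u=|\Phi^+|-|\Psi^+|$. We show that the class contributes at most about $N^{-u}(\dim\xi)^{-\theta}$ to (1.1), where $\theta$ is a combinatorial invariant of $\Psi$. This requires sharp bounds for orbital integrals. We deduce them from one convergent complex integral, using resolution of singularities in the manner of Igusa and a volume bound of the kind proved by Oesterlé [Oe].

Second, and this is the main step, we count the stable classes of each type $\Psi$. As in Frenkel, Langlands and Ngô [FLN], we view them as rational points of $T/W$. The level imposes congruences on these points, which generalize the congruence $\operatorname{tr}\gamma\equiv2\bmod N^2$ used in [SX]. We prove that the count is always compensated by $N^{-u}(\dim\xi)^{-\theta}$ when $X<V$.

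Third, the terms from proper Levi subgroups are reduced to the same count by an inequality on root systems.

### 1.6. Notation

We write $A\lesssim B$ for $A\ll_\epsilon(XN)^\epsilon B$. The symbol $c_v$ denotes constants $\ge1$ which depend only on fixed data, equal $1$ for almost all $v$, and may change from line to line. Absolute values are extended from $F_v$ to $\overline F_v$. Norms are maximum norms in fixed bases. We fix a sufficiently large finite set $S_0$ of finite places; it may meet $S_1$ and the support of $\mathfrak n$.

The absolute root system of $G$ is $\Phi$, with Weyl group $W$ and fundamental weights $\omega_i$, numbered as in [Bo]. For $\Psi\subset\Phi$ we put $u(\Psi)=|\Phi^+|-|\Psi^+|$.

### 1.7. Structure of the paper

Section 2 recalls the trace formula, and Section 3 bounds orbital integrals. Section 4 contains the inequalities on root systems. Section 5 counts stable classes. The results above are proved in Section 6.

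## 2. Background materials

### 2.1. The trace formula

Let $f$ equal $\tau_\lambda$ at $S_1$ and the characteristic function of $K(\mathfrak n)$ elsewhere. Theorem 6.1 of [Ar], applied to $\operatorname{Res}_{F/\mathbb Q}G$, gives
$$|\hat\mu_{\mathcal F}(\hat\tau_\lambda)-\tau_\lambda(1)|\ll\frac1{\dim\xi}\sum_{(M,\gamma)\ne(G,1)}\frac{\operatorname{vol}(I(F)A_M\backslash I(\mathbb A_F))}{\operatorname{vol}(\bar I(F_\infty)/A_M)}\,|\Theta_M(\gamma,\xi)|\,O^M_\gamma(f_M).\tag{2.1}$$
The notation is as follows.

- $M$ runs over finitely many cuspidal Levi subgroups. Here $A_M$ is the identity component of the real points of the $\mathbb Q$-split center, and cuspidal means that $M(F_\infty)/A_M$ has a compact maximal torus. Proper $M$ therefore occur only when $F=\mathbb Q$.
- $\gamma$ runs over the semisimple conjugacy classes of $M(F)$ which are elliptic at infinity.
- $I$ is the connected centralizer of $\gamma$ in $M$, and $\bar I$ is its real inner form which is compact modulo $A_M$.
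- $f_M$ is the constant term of $f$, and $\Theta_M$ is the function denoted $\Phi_M$ by Arthur.

We write $\Psi_\gamma\subset\Phi_M$ for the root systems of $I$ and $M$, and put $D^M(\gamma)=\prod_{\alpha\in\Phi_M\setminus\Psi_\gamma}(1-\alpha(\gamma))$. After conjugating $K$, we may assume that its hyperspecial factors are in good position relative to the groups $M$.

### 2.2. Characters and constant terms

**Lemma 2.1.** *With $\Lambda$ running over the Weyl orbit of the infinitesimal character at $v$,*
$$|D^M(\gamma)|_\infty^{1/2}\,|\Theta_M(\gamma,\xi)|\ll\prod_{v\mid\infty}\max_\Lambda\prod_{\alpha\in\Psi_\gamma^+}|\langle\Lambda,\alpha^\vee\rangle|.$$

*Proof.* We use the formula for stable discrete series characters ([Ar, §4], [GKM, §§3–4]). On the closure of each component of the regular set of the elliptic torus, $\Theta_M$ is a combination of the finite-dimensional characters of $M$ with infinitesimal characters $\Lambda$. The coefficients are bounded independently of $\xi$, and they vanish unless $|e^\Lambda|\le1$ on that component. Now apply the Weyl character formula at the possibly singular element $\gamma$ ([CC]; see [ST, §6.4]). ∎

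**Lemma 2.2.**

1. *Let $v\in S_1$ and $\kappa=\langle\rho,\lambda_v\rangle$. Then $|\hat\tau_{\lambda_v}|\ll(1+\kappa)^dq_v^\kappa$ on the tempered dual. Moreover $f_{v,M}=\sum c_\mu\tau^M_\mu$, where $\mu$ runs over $M$-dominant cocharacters in the convex hull of $W\lambda_v$, and $c_\mu q_v^{\langle\rho_M,\mu\rangle}\ll(1+\kappa)^dq_v^\kappa$.*
2. *Let $v\notin S_1$ and $\eta=|\mathfrak n|_v$. Then $f_{v,M}\le c_v\eta^{u(\Phi_M)}$, and $\|\operatorname{Ad}m-1\|\le c_v\eta$ on its support.*

*Proof.* Macdonald's formula expresses $q_v^{-\kappa}\hat\tau_{\lambda_v}$ as a combination of boundedly many Weyl characters of highest weight $\lambda_v+O(1)$, with bounded coefficients. This gives the first bound. The function $f_{v,M}$ has the same Satake transform, so the Plancherel formula for $M$ gives the same bound for $\|f_{v,M}\|_2$. Part (1) follows because $\|\tau_\mu^M\|_2\ge q_v^{\langle\rho_M,\mu\rangle}$.

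For (2), let $mn$ lie in the parabolic subgroup defining the constant term. If $mn$ is within $c_v\eta$ of $1$, then so are $m$ and $n$. The set of such $n$ has volume at most $c_v\eta^{u(\Phi_M)}$. ∎

## 3. Uniform bounds on orbital integrals

Fix $M$. The Killing form of $G$ is nondegenerate on the Lie algebra of every reductive subgroup $I$ of maximal rank. The square root of its Gram determinant defines a Haar measure $|\omega_I|_v$, and hence an invariant measure on the manifold $(M/I)(F_v)$. For a semisimple $\gamma\in M(F_v)$ with connected centralizer $I$, and for $\Omega\subset M(F_v)$, put
$$J(\gamma,\Omega)=|D^M(\gamma)|_v^{1/2}\operatorname{vol}\{x\in(M/I)(F_v):x\gamma x^{-1}\in\Omega\}.$$
Let $\mathcal V=\bigwedge^{|\Phi_M^+|}\operatorname{Lie}M_{\rm ad}$. On the support of $\tau^M_\mu$ we have $\|m|_{\mathcal V}\|\le c_vq_v^{2\langle\rho_M,\mu\rangle}$.

**Proposition 3.1.** *Uniformly in $v$, $\gamma$, $R\ge1$ and $0<\eta\le1$,*
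$$J\big(\gamma,\{\|m|_{\mathcal V}\|\le R^2\}\big)\ll R\,(1+\log_{q_v}R)^{\dim M},$$
$$J\big(\gamma,\{\|\operatorname{Ad}m-1\|\le c_v\eta\}\big)\ll\eta^{\frac12\dim M/I}.$$

### 3.1. Two lemmas

**Lemma 3.2.** *Let $n=\dim M/I$, and let $E/F_v$ be Galois of bounded degree. Let $z_1,\dots,z_n$ be rational functions on $(M/I)_E$ whose pullbacks to $M$ are quotients of polynomials of bounded degree. Then the integral of $|dz_1\cdots dz_n|$ over the $F_v$-points where the $z_i$ are regular and $|z_i|\le R_i$ is $O(\prod R_i)$, uniformly in $v$.*

*Proof.* After scaling we may take $R_i=1$. Write $z_i=\sum_jb_jz_{ij}$, where $(b_j)$ is an $\mathcal O_v$-basis of $\mathcal O_E$ and the $z_{ij}$ are defined over $F_v$. The $z_{ij}$ are combinations of conjugates of $z_i$, so they have bounded degree. They take values in $\mathcal O_v$ on our set.

By the ultrametric inequality it suffices to integrate each $|dz_{1j_1}\cdots dz_{nj_n}|$. By Bézout's theorem, the map $(z_{ij_i})_i$ has fibers of bounded size on its étale locus. The integral is therefore $O(\operatorname{vol}\mathcal O_v^n)$. ∎

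**Lemma 3.3.** *Let $Y$ be a smooth variety of dimension $n$ over a number field $k\subset\mathbb C$, with a nowhere vanishing $n$-form $\omega$. Let $Q=\max|g_j|$, where the $g_j$ are finitely many regular functions without common zero. Suppose that $\int_{Y(\mathbb C)}Q^{-1-\epsilon}|\omega|^2<\infty$ for all $\epsilon>0$.*

*Then there are finitely many tuples $(z_1,\dots,z_n)$ of rational functions, each with a set $\mathcal I$ of indices, with the following property. For every finite place $v$ and every point of $Y(\overline k_v)$, one of the tuples is regular at that point and satisfies there*
$$|z_i|\le c_v,\qquad |z_i|\ge (c_vQ)^{-1}\ \ (i\in\mathcal I),\qquad\Big|\frac{\omega}{dz_1\cdots dz_n}\Big|\le c_v\,Q^{1/2}\prod_{i\in\mathcal I}|z_i|^{-1}.$$

*Proof.* By Hironaka's theorem, $Y$ has a smooth projective compactification with the following property. It is covered by finitely many affine charts with étale coordinates $z_i$, in which $\omega$ is a unit times $\prod z_i^{a_i}\,dz$ and the $g_j$ generate the fractional ideal $(\prod z_i^{-b_i})$. We may include $1$ among the $g_j$, so that $b_i\ge0$; this changes $Q$ by a bounded factor in the only case we use, where $Q\ge1$, and we assume it done. We also take $a_i=b_i=0$ when $z_i$ has no zero on the chart.

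Convergence of the complex integral means that $2a_i+(1+\epsilon)b_i>-2$ for all $\epsilon>0$. Thus $a_i+1\ge-b_i/2$, and $a_i\ge0$ if $b_i=0$. Take $\mathcal I=\{i:b_i>0\}$.

The compactification is projective. Hence every $\overline k_v$-point lies in a chart on which any prescribed finite set of regular functions is bounded by $c_v$ at that point [BG, §2.6]. Apply this to the $z_i$, to the units and their inverses, and to the functions expressing the equality of ideals. ∎

### 3.2. Proof of Proposition 3.1

**Step 1: a parametrization.** We may assume that $M$ is adjoint. Fix a maximal torus $T$, split over a number field $k$. Over a Galois extension $E/F_v$ of bounded degree containing $k$, write $\gamma=gtg^{-1}$ with $t\in T(E)$. Let $H$ be the connected centralizer of $t$. We identify $M/I$ with $M/H$ over $E$ by $x\mapsto xg$.

Let $L$ be the centralizer of $Z(H)^0$, and let $P=LU$ be a parabolic subgroup with opposite radical $\bar U$. Then $t=\zeta s$, where $\zeta\in Z(L)^0$ and $s$ belongs to a fixed finite set of torsion points. There are finitely many triples $(H,P,s)$, and we enlarge $k$ so that all are defined over it. Put $\varrho=|\det(\operatorname{Ad}\zeta|\operatorname{Lie}U)|^{1/2}$.

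The translates of the big cell cover the Chevalley model of $M/P$. Hence every $x\in(M/H)(\overline F_v)$ can be written $x=\dot w\bar uu'y$. Here $\dot w$ represents a Weyl element, $\bar u\in\bar U$ has coordinates bounded by $c_v$, $u'\in U$ and $y\in L/H$. Then
$$xtx^{-1}=(\dot w\bar u)\,u\ell\,(\dot w\bar u)^{-1},\qquad \ell=yty^{-1},\quad u=u'\ell u'^{-1}\ell^{-1}.$$
The map $u'\mapsto u$ has Jacobian $\prod_{\alpha\subset U}(1-\alpha(t))$. It follows that
$$|D^M(\gamma)|^{1/2}\,|dx|\le c_v\,\varrho^{-1}\,|d\bar u\,du\,dy|.\tag{3.1}$$
The coordinates of $\bar u$, $u$ and $y$ are rational functions of $x$ whose degrees are bounded independently of $\gamma$.

**Step 2: a complex integral.** Let $\mathcal V_0=\bigwedge^{|\Phi_L^+|}\operatorname{Lie}L\otimes\bigwedge^{\rm top}\operatorname{Lie}\bar U\subset\mathcal V$. On the fixed variety $Y=U\times L/H$ put
$$Q(u,y)=\|(u\cdot ysy^{-1})|_{\mathcal V_0}\|.$$
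Composing this map with the projection to $\mathcal V_0$ gives an operator of finite order. So $Q\ge1$, up to a constant at the complex place.

We claim that $\int_{Y(\mathbb C)}Q^{-1-\epsilon}<\infty$. Use Hermitian norms, and let $v_0\in\mathcal V_0$ be the lowest weight vector. Let $Q_L(y)$ be the norm of $ysy^{-1}$ on $\mathcal V_0$. By the Cartan decomposition there are $k_1,k_2$ in the maximal compact subgroup of $L(\mathbb C)$ with $ysy^{-1}k_1v_0=Q_L(y)\,k_2v_0$. Hence $Q(u,y)\ge Q_L(y)\,\|k_2^{-1}uk_2v_0\|$, and the integral is at most
$$\int_{U(\mathbb C)}\|uv_0\|^{-1-\epsilon}\ \cdot\ \int_{(L/H)(\mathbb C)}Q_L(y)^{-1-\epsilon}.$$
The first factor is a Gindikin–Karpelevich integral in its domain of convergence. For the second, $Q_L(y)^{-1}$ is at most Harish-Chandra's function $\Xi$ of $L(\mathbb C)$ at $ysy^{-1}$. A theorem of Harish-Chandra states that $\Xi$, divided by a large power of the logarithmic norm, is integrable over every semisimple conjugacy class ([HC]; see [Wa, §9.3.1]). This proves the claim.

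**Step 3: the first bound.** Suppose that $\|(xtx^{-1})|_{\mathcal V}\|\le R^2$. The element $\zeta$ acts on $\mathcal V_0$ by a scalar of absolute value $\varrho^{-2}$, so $Q(u,y)\le c_vR^2\varrho^2$. Also $\varrho\le c_vR$, because $\varrho^2$ is the absolute value of an eigenvalue of $t$ on $\mathcal V$.

By (3.1) and Lemma 3.3, in each chart the measure is at most
$$c_vR\prod_{i\in\mathcal I}|z_i|^{-1}\,|d\bar u\,dz|,$$
and $c_v^{-1}R^{-4}\le|z_i|\le c_v$ for $i\in\mathcal I$. Each such $|z_i|$ takes $O(1+\log_{q_v}R)$ values in $|E^\times|$. For fixed values, Lemma 3.2 bounds the integral by $O(R)$.

**Step 4: the second bound.** If $H\ne L$, some $\alpha(t)$ is a nontrivial root of unity of bounded order. The set is then empty unless $\eta\ge1/c_v$, and the first bound applies.

If $H=L$, then $\ell=t$. Since $\operatorname{Ad}(ut)$ is triangular, both $t$ and $u$ are within $c_v\eta$ of $1$. Now (3.1) and Lemma 3.2 give $O(\eta^{\dim U})$. ∎

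## 4. Lemmas on root systems

### 4.1. Gauges

A *gauge* is an even function $w:\Phi\to\mathbb R_{\ge0}$ such that $w(\alpha)\le w(\beta)+w(s_\alpha\beta)$ whenever $\alpha\not\perp\beta$. Our two examples are $|\langle\alpha,\mu\rangle|$ and $\log(1+|\langle\Lambda,\alpha^\vee\rangle|)$. For a symmetric set of roots $\Psi$, put $w(\Psi)=\sum_{\alpha\in\Psi^+}w(\alpha)$.

For a closed subsystem $\Psi$, let $\theta(\Psi)$ be the largest number such that
$$w(\Phi\setminus\Psi)\ge\theta(\Psi)\,w(\Phi)\quad\text{for all gauges }w.$$
It is invariant under automorphisms of $\Phi$ and decreases as $\Psi$ grows.

For $\alpha\in\Psi$, let $m_\alpha$ be the number of $\beta\in\Phi^+\setminus\Psi$ not orthogonal to $\alpha$. Summing the gauge inequality over these $\beta$ gives $m_\alpha w(\alpha)\le2\sum w(\beta)$. Therefore
$$\theta(\Psi)\ge\frac1{1+\max_{\beta\notin\Psi}c(\beta)},\qquad c(\beta)=\sum_{\alpha\in\Psi^+,\ \alpha\not\perp\beta}\frac2{m_\alpha}.\tag{4.1}$$

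**Lemma 4.1.** *If $\Psi\ne\Phi$, then $m_\alpha\ge2$, $u(\Psi)\ge r=\delta d$ and $\theta(\Psi)\ge\delta$.*

*Proof.* The span of $\Phi\setminus\Psi$ is $W$-stable, so it is the whole space. This gives $u(\Psi)\ge r$ and $m_\alpha>0$. The involution $s_\alpha$ shows that $m_\alpha$ is even.

Consider the planes through $\beta$ which contain $m\ge3$ positive roots. Inspection of the root systems gives $\sum(m-2)=h-2$. If $\beta\notin\Psi$, each such plane contains at most $m-2$ roots of $\Psi^+$. So $c(\beta)\le h-2$. ∎

In the classical types, the root system of a centralizer or a Levi subgroup is a product of blocks supported on disjoint sets of coordinates. In type $A_{n-1}$, let $k+1$ be the number of blocks. In types $B_n$, $C_n$, $D_n$, let $k$ be the number of blocks of type $\mathrm{GL}$; the others have type $B$, $C$ or $D$. Blocks of size one are allowed.

**Lemma 4.2.** *In the classical types $\theta(\Psi)\ge k/r$. If there is a nonempty block of type $D$, then $\theta(\Psi)\ge k/(n-1)$.*

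*Proof.* Assume $k\ge1$. We bound the contribution to $c(\beta)$ of a block of size $a$.

In type $A$ we have $m_\alpha=2(n-a)\ge2k$, and the contribution is at most $(a-1)/k$.

In a block of type $B$, $C$ or $D$, the root $\beta$ is non-orthogonal to at most $2(a-1)$ roots $e_i\pm e_j$, each with $m_\alpha\ge4(n-a)$. In types $B$ and $C$ it is also non-orthogonal to at most one root $e_i$ or $2e_i$, with $m_\alpha\ge2(n-a)$. So the contribution is at most $a/(n-a)\le a/k$ for $B$ and $C$, and at most $(a-1)/(n-a)\le(a-1)/k$ for $D$.

In a block of type $\mathrm{GL}$ we have $m_\alpha\ge\max(2,\,4(k-1)+2(a-2))$. Thus $m_\alpha\ge2k$, and $m_\alpha\ge4k$ if $a\ge4$. The number of roots non-orthogonal to $\beta$ is $0$, $a-1$ or $2(a-2)$. In each case the contribution is at most $(a-1)/k$.

Summing gives $c(\beta)\le(r-k)/k$, with a gain of $1/k$ if there is a block of type $D$. ∎

**Lemma 4.3.** *Let $\Psi$ have corank $k$, with $1\le k<r$. Then $\theta(\Psi)\ge\theta_k$ and $u(\Psi)\ge u_k$, as listed in Table 1. For $D_4$ we exclude $\Psi=A_3$.*

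| $\Phi$ | $\theta_1,\dots,\theta_{r-1}$ | $u_1,\dots,u_{r-1}$ |
|---|---|---|
| $D_4$ | 4/7, 3/5, 4/5 | 9, 9, 11 |
| $G_2$ | 2/3 | 5 |
| $F_4$ | 20/47, 2/3, 7/8 | 15, 20, 23 |
| $E_6$ | 2/7, 1/2, 2/3, 9/11, 10/11 | 16, 24, 30, 33, 35 |
| $E_7$ | 3/11, 1/2, 2/3, 7/9, 15/17, 16/17 | 27, 43, 51, 57, 60, 62 |
| $E_8$ | 4/13, 9/17, 11/16, 4/5, 13/15, 27/29, 28/29 | 57, 84, 100, 108, 114, 117, 119 |

*Table 1.*

*Proof.* We may enlarge $\Psi$ to a Levi subsystem of the same rank $j=r-k$. The values $u_k$ are read from the Dynkin diagram.

In the simply laced case $m_\alpha=2(h-h')$, where $h'$ is the Coxeter number of the component of $\Psi$ containing $\alpha$. A root $\beta\notin\Psi$ projects to zero or to a minuscule weight on each component. So for $j=1,\dots,7$ it is non-orthogonal to at most $p_j=1,2,4,6,10,16,27$ roots of $\Psi^+$. Also $h'\le h_j=2,3,4,6,8,12,18$. Hence $c(\beta)\le p_j/(h-h_j)$. For $A_1^3\subset D_4$ we get $c(\beta)\le3/4$.

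For $G_2$ we have $m_\alpha=4$. For $F_4$, we have $m_\alpha=14$ when $j=1$. When $j=2$, we have $m_\alpha\ge12$, and $c(\beta)$ has at most three terms. For $B_3$ we have $m_\alpha=8$ on long roots and $10$ on short roots, so $c(\beta)\le\frac34+\frac35=\frac{27}{20}$. The case $C_3$ is dual to this one, and $A_2A_1$ gives less. ∎

### 4.2. Cuspidal Levi subgroups

Put $d(\Xi)=|\Xi|+\operatorname{rk}\Xi$. Fix gauges $a,b$ and a number $s\ge0$. For a subsystem $\Xi$ with irreducible components $\Xi_i$, define
$$g(\Xi)=s|\Xi^+|+\sum_i\max\big(b(\Xi_i),\ a(\Xi_i)-s\,d(\Xi_i)\big).$$

**Lemma 4.4.** *Let $\Xi$ be the set of roots orthogonal to a nonempty set of pairwise orthogonal roots. Put $z=a(\Phi)-b(\Phi)-sd$. Then*
$$g(\Xi)-s|\Phi^+|-b(\Phi)\le\max(\delta z,z).$$

*Proof.* It suffices to treat $\Xi=\beta^\perp$. Indeed, that case gives $g(\beta^\perp)\le g(\Phi)$ for irreducible systems, hence for all systems by additivity, and we can then iterate.

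For some partition $\Xi=\Xi'\sqcup\Xi''$ into unions of components, the left side equals
$$a(\Xi')-b(\Phi\setminus\Xi'')-s\,(u+d(\Xi')),\qquad u=u(\Xi).$$
We show that this is at most $\kappa z$ with $\kappa=\max(\delta,1-\theta(\Xi'))$. By Lemma 4.1 it is enough to prove
$$1-\theta(\Xi')\le\theta(\Xi''),\qquad(1-\theta(\Xi'))\,d\le u+d(\Xi').$$
The first inequality is trivial if $\Xi'$ or $\Xi''$ is empty. Otherwise $\Phi$ is classical, and it follows from Lemma 4.2.

The second is trivial if $\Xi'$ is empty. In general it is equivalent to $\theta(\Xi')\,d\ge u+d(\Xi'')+r-\operatorname{rk}\Xi$. We check each $\Xi$.

- For $A_{n-3}\subset A_{n-1}$, Lemma 4.2 reduces it to $2n+2\ge2n-1$.
- For $B_{n-1}\subset B_n$ and $C_{n-1}\subset C_n$, it reduces to $2n+1\ge2n$.
- In the exceptional types, $\Xi$ is irreducible of corank one and $u=5,15,21,33,57$. Table 1 gives $\theta_1d\ge u+1$.
- There remain $A_1B_{n-2}$ and $A_1C_{n-2}$, with $n\ge3$ and $u=4n-5$, and $A_1D_{n-2}$, with $u=4n-7$. If $\Xi'$ has rank one, then $(1-\theta(\Xi'))d\le h+1\le u+3$. Otherwise $d(\Xi'')\le3$. The block estimates above give $1/\theta(\Xi)\le\frac n2+\frac1{2n-3}$ in types $B$ and $C$, where the root of $A_1$ has $m_\alpha=4n-6$. They give $1/\theta(\Xi)\le\frac n2$ in type $D$. In both cases $\theta(\Xi)\,d\ge u+4$. ∎

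## 5. Bounding the number of stable conjugacy classes

Put $\lambda_v=0$ for $v\notin S_1$. Let $\mathcal C$ be the set of stable classes containing a semisimple $\gamma\in G(F)$ which is elliptic at infinity and satisfies the following conditions.

- **(C1)** For $v\in S_1$, and for finite $v\notin S_0$, the element $\gamma$ is $G(F_v)$-conjugate into $K_v\lambda_v(\varpi_v)K_v$.
- **(C2)** For finite $v\notin S_1$, we have $|\alpha(\gamma)-1|_v\le|\mathfrak n|_v$ for all roots $\alpha$.

**Proposition 5.1.** *We have $|\mathcal C|\lesssim X$. Uniformly in $Y\ge1$,*
$$\sum_{1\ne\gamma\in\mathcal C}N^{-u(\Psi_\gamma)}\,Y^{-\theta(\Psi_\gamma)}\lesssim\mathcal E\!\left(\frac X{N^dY}\right).$$

### 5.1. Coordinates

Let $\widetilde G$ be the simply connected cover, with center $Z$ and maximal torus $T$. Let $\chi_i=\sum_{\mu\in W\omega_i}e^\mu$, viewed as class functions. They identify $T/W$ with $\mathbb A^r$. The group $\Gamma=\operatorname{Gal}(\overline F/F)$ permutes the nodes $i$. Complex conjugation acts by $-w_0$, because there is a compact maximal torus.

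A lift $\tilde\gamma\in\widetilde G(\overline F)$ of $\gamma$ satisfies $\sigma\tilde\gamma=c_\sigma\tilde\gamma$ for a cocycle $c$ with values in $Z$. By (C1), its class is unramified outside $S_0\cup S_1$. There are $O(1)^{1+|S_1|}\lesssim1$ such classes, so we may fix the cocycle $c$. Let $E/F$ be a Galois extension of bounded degree which splits $G$, $Z$ and $c$.

The point $\chi(\tilde\gamma)$ determines the stable class of $\gamma$. Indeed, if $\tilde\gamma'=x\tilde\gamma x^{-1}$, then $x^{-1}\sigma(x)$ lies in the centralizer of $\tilde\gamma$, which is connected.

The coordinates $a_i=\chi_i(\tilde\gamma)\in E$ satisfy $\sigma a_i=\omega_{\sigma i}(c_\sigma)\,a_{\sigma i}$. For a $\Gamma$-stable set $B$ of nodes, these equations define an $F$-structure $V_B$ on $E^B$, by Hilbert's Theorem 90.

At infinite places $a_i=O(1)$. Let $w$ be a place of $E$ above a finite $v$. Eigenvalues are bounded by operator norms, so
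$$|a_i|_w\le R_{i,w}=q_v^{\langle\omega_i,-w_0\lambda_v\rangle},$$
where $w$ is used to identify the local and global root data. Put $R_i=\prod_wR_{i,w}^{[E_w:F_v]/[E:F]}$. Then
$$R_i=X^{x_i},\qquad x_i=\langle\omega_i,\nu\rangle,\qquad\sum_ix_i=1,\tag{5.1}$$
for a $\Gamma$-invariant dominant real coweight $\nu$, which is arbitrary if $X=1$. We write $x_J=\sum_{i\in J}x_i$.

Finally let $T(\eta)=\{t\in T(\overline F_v):|\omega_i(t)-1|\le\eta\text{ for all }i\}$. By (C2), at each place $w\mid\mathfrak n$ of $E$ the element $\tilde\gamma$ is conjugate into $z_wT(\min(1,c_v|\mathfrak n|_v))$ for some $z_w\in Z$. There are $\lesssim1$ choices for $(z_w)$, and we fix one. Let $\mathcal A\subset E^r$ be the resulting set of points $\chi(\tilde\gamma)$.

### 5.2. Congruences

Let $B_1,\dots,B_m$ be disjoint $\Gamma$-stable sets of nodes. Let $\mathsf E_b$ be a multiset of $|B_b|$ positive integers. We call these data a *tower* if the following holds for all $v$, $b$, $\eta\le1$ and $t\in T(\eta)$.

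> There is a matrix $A$ with $\|A^{\pm1}\|\le c_v$ such that, whenever $t'\in T(\eta)$ and $\chi_i(t')=\chi_i(t)$ for $i\in B_1\cup\dots\cup B_{b-1}$, the coordinates of $A\,(\chi_i(t')-\chi_i(t))_{i\in B_b}$ are bounded by the numbers $c_v\eta^e$, $e\in\mathsf E_b$.

In types $B$, $C$, $D$, write $y_i=t_i+t_i^{-1}$ and $s_\pm=\prod(t_i^{1/2}\pm t_i^{-1/2})$, so that $s_\pm^2=\prod(y_i\pm2)$. At the non-spin nodes, $\chi_j$ is the $j$-th elementary symmetric function of the $y_i$. In type $B$ we have $\chi_n=s_+$, and in type $D$ we have $\chi_n\pm\chi_{n-1}=s_\pm$.

Let $\varphi_j$ be the $j$-th elementary symmetric function of the $y_i-2$. It is $O(\eta^{2j})$ on $T(\eta)$. So the non-spin nodes in their natural order, with exponents $2j$, form a tower. We call it the *plain tower*.

**Lemma 5.2.** *The following are towers. Each block is written as nodes : exponents.*

| Type | Tower |
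|---|---|
| $A_{n-1}$ | $\{b,n-b\}:\{2b,2b+1\}$ for $b<n/2$; then $n/2:n$ if $n$ is even |
| $B_n$ | $n:2$; then $j:2j+2$ for $j=1,\dots,n-1$ |
| $D_n$, without triality | $\{n-1,n\}:\{2,n\}$; then $j:2j+2$ for $j=1,\dots,n-2$ |
| $D_4$, with triality | $\{1,3,4\}:\{2,4,4\}$; $\ 2:6$ |
| $G_2$ | $1:2$; $\ 2:6$ |
| $F_4$ | $4:2$; $\ 1:6$; $\ \{2,3\}:\{8,12\}$ |
| $E_6$ | $\{1,6\}:\{2,5\}$; $\ 2:6$; $\ \{3,4,5\}:\{8,9,12\}$ |
| $E_7$ | $7:2$; $\ 1:6$; $\ 2:8$; $\ 6:10$; $\ \{3,4,5\}:\{12,14,18\}$ |
| $E_8$ | $8:2$; $\ 1:8$; $\ 7:12$; $\ 2:14$; $\ \{3,4,5,6\}:\{18,20,24,30\}$ |

*Proof.* In each row the exponents are the degrees of $W$. For each degree $e$, choose a polynomial $f_e$ in the $\chi_i$ whose leading term at $1\in T$ is a basic invariant of degree $e$. The $f_e$ are local coordinates at $\chi(1)$, and $|f_e|\le c_v\eta^e$ on $T(\eta)$.

For $b=1$, the span of the $\chi_i-\chi_i(1)$, $i\in B_1$, has a basis vanishing to the listed orders. The difference $\chi_1-\chi_{n-1}$ in type $A$, and $\chi_1-\chi_6$ in type $E_6$, is odd. The function $s_-$ vanishes to order $n$. In the triality case, the differences vanish to order $4$.

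Suppose for the moment that

$(*)$ for each $b$, the $\chi_i$ of the first $b$ blocks, together with the $f_e$ of the later blocks, are local coordinates at $\chi(1)$.

Let $b\ge2$ and $e_0=\min\mathsf E_b$. We may assume $\eta<1/c_v$. Then all these coordinate changes are analytic on a polydisc containing $\chi(T(\eta))$, with bounds depending only on $c_v$. Write $\Delta$ for the difference of values at $t'$ and $t$. The system for $b-1$ gives $|\Delta\chi|\le c_v\eta^{e_0}$. Expanding in the system for $b$ gives, for $e\in\mathsf E_b$,
$$\Delta f_e=\sum_{i\in B_b}\frac{\partial f_e}{\partial\chi_i}\,\Delta\chi_i+O(c_v\eta^{\min\mathsf E_{b+1}})+O(c_v\eta^{2e_0}).$$
Both errors are $O(c_v\eta^e)$ in every row of the table. The matrix $A=(\partial f_e/\partial\chi_i)$ has bounded inverse by $(*)$. So the tower property follows from $(*)$.

Condition $(*)$ says that certain leading minors of the Jacobian $(\partial\chi_i/\partial f_e)$ at $\chi(1)$ are nonzero.

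In type $A$, replace the $\chi_i$ of the first $b$ blocks by the power sums of exponents $m=\pm1,\dots,\pm b$. The minor becomes a Vandermonde determinant $\det(m^e)$, $2\le e\le2b+1$.

In types $B$ and $D$, take $f_{2j}=\varphi_j$, together with $s_-$ in type $D$. Then $(*)$ follows from $s_+^2=\sum_j4^{n-j}\varphi_j$. This also covers triality. For $G_2$ it is clear.

In the remaining types the entries of the Jacobian are higher Dynkin indices. Those in the first column are nonzero by Mehta [Me], and we scale them to $1$. With rows and columns in the order of the tower, the relevant corners for $F_4$, $E_6$, $E_7$, $E_8$ are
$$\begin{pmatrix}1&2\\1&-8\end{pmatrix},\qquad\begin{pmatrix}1&1&4\\1&-1&0\\1&1&-6\end{pmatrix},$$
$$\begin{pmatrix}1&3&24&36\\1&-2&-16&36\\1&10&-88&-132\\1&-2&224&-444\end{pmatrix},\qquad\begin{pmatrix}1&18&84&288\\1&-24&252&-1728\\1&216&-3348&9792\\1&-528&-4284&131328\end{pmatrix}.$$
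All their leading minors are nonzero.

Up to the triangular passage from orbit sums to characters, these are the indices tabulated in [RSV, Appendix A]. They can also be checked as follows. For the degrees $e>2$ involved, the entry is proportional to $\sum_{\mu\in W\omega_i}P_e(\mu)$, where $P_e$ is the harmonic invariant of degree $e$. So the lower rows for $E_8$ are coefficients of theta series, namely of the cusp forms of weights $12$, $16$ and $18$; the contribution $2^e$ of the doubled roots is removed from the fourth coefficient. The lower rows for $E_7$ are coefficients of the Jacobi cusp forms of index one and weights $10$, $12$ and $14$. ∎

### 5.3. Counting points in a tower

Fix a tower. For a set $J$ of its nodes, let $e(J)$ be the sum over $b$ of the $|J\cap B_b|$ smallest elements of $\mathsf E_b$.

**Lemma 5.3.**

1. *Consider points of $\mathcal A$ with given coordinates in $B_1,\dots,B_{b-1}$. Suppose that their $B_b$-coordinates lie on a variety of dimension $\le k$ and bounded degree. Then these coordinates take $\ll\max X^{x_J}N^{-e(J)}$ values, the maximum being over $J\subset B_b$ with $|J|\le k$.*
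2. *Suppose that the tower contains all nodes. Then a fixed variety of dimension $k$ contains $\ll\max_{|J|\le k}X^{x_J}N^{-e(J)}$ points of $\mathcal A$.*

*Proof.* (1) Subtract one of the points from the others. The differences lie in an adelic convex body in $V_{B_b}\otimes\mathbb A_F$. It is defined by the bounds $O(1)$ at infinity, by the tower property above $\mathfrak n$, and by the bounds $R_{i,w}$ elsewhere.

By reduction theory for the general linear group, there are an $F$-basis $(v_l)$ of $V_{B_b}$ and ideles $\ell_l$ with the following property. Up to factors $c_v$, the body is the box of all $\sum\xi_lv_l$ with $|\xi_l|_v\le|\ell_l|_v$.

Our points thus lie in a grid whose sides have $O(1+|\ell_l|)$ elements. Slicing by coordinate hyperplanes shows that a variety of dimension $\le k$ and bounded degree contains $\ll\max_{|L|\le k}\prod_{l\in L}|\ell_l|$ grid points.

Given $L$, choose a nonzero Plücker coordinate $p\in E$ of $\bigwedge_{l\in L}v_l$, indexed by $J\subset B_b$ with $|J|=|L|$. The vectors $\ell_lv_l$ lie in a bounded dilate of the body. Therefore $|p|_w\prod_{l\in L}|\ell_l|_v$ is at most $c_v|\mathfrak n|_v^{e(J)}$ above $\mathfrak n$, is $O(1)$ at infinity, and is at most $c_v\prod_{i\in J}R_{i,w}$ elsewhere. The product formula gives $\prod_{l\in L}|\ell_l|\ll X^{x_J}N^{-e(J)}$.

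(2) Project to the first block. The points over which the fiber has dimension $k-j$ lie on a variety of dimension $\le j$. Apply (1) and continue with the fibers. The degrees remain bounded, since the fibers vary in fixed algebraic families. ∎

### 5.4. Proof of Proposition 5.1

Lemma 5.3(2) with $k=r$ gives $|\mathcal C|\lesssim X$.

For the main estimate, fix the type $\Psi\ne\Phi$ of the centralizer. In the classical types, also fix the sizes and kinds of its blocks. We will bound the number of corresponding points by a sum of $O(1)$ terms $X^{x_J}N^{-e(J)}$, in which
$$\text{(a)}\ \ x_J\le\theta(\Psi),\qquad\qquad\text{(b)}\ \ d\,x_J\le u(\Psi)+e(J).$$
This suffices. Indeed, with $\kappa=\max(x_J,\delta)$, Lemma 4.1 then gives
$$X^{x_J}N^{-e(J)-u(\Psi)}Y^{-\theta(\Psi)}\le\big(X/N^dY\big)^\kappa.$$
If some root takes the value $-1$ at $\gamma$, then $\mathfrak n\mid2$ by (C2), and (b) is not needed. If the stratum is finite, we take $J=\emptyset$.

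**Exceptional types and triality.** The points lie on a fixed variety whose dimension $k$ is the corank of $\Psi$. We apply Lemma 5.3(2). In the triality case $\Psi\ne A_3$, because the Weyl class of $\Psi$ is $\Gamma$-stable, while the three classes of type $A_3$ are permuted transitively.

By (5.1), $x$ is a convex combination of the columns of the inverse Cartan matrix, averaged over $\Gamma$ and normalized to have sum $1$. Conditions (a) and (b) are linear in $x$, so it is enough to check them on these columns, which are listed in [Bo]. Table 2 records the maxima over the columns and over $|J|=1,\dots,r-1$.

| $\Phi$ | $\max x_J$ | $\lceil\max(d\,x_J-e(J))\rceil$ |
|---|---|---|
| $D_4$ | 2/5, 3/5, 4/5 | 6, 9, 11 |
| $G_2$ | 2/3 | 4 |
| $F_4$ | 2/5, 2/3, 7/8 | 13, 19, 23 |
| $E_6$ | 2/7, 10/21, 2/3, 9/11, 10/11 | 15, 22, 27, 32, 34 |
| $E_7$ | 1/4, 11/25, 20/33, 36/49, 6/7, 16/17 | 22, 33, 42, 51, 58, 62 |
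| $E_8$ | 2/9, 2/5, 50/91, 15/22, 27/34, 15/17, 22/23 | 38, 62, 76, 89, 100, 109, 118 |

*Table 2.*

Each entry is at most the corresponding entry of Table 1, whose rows are nondecreasing. This proves (a) and (b) for $|J|<r$. If $|J|=r$, then $\Psi=\emptyset$, and both are equalities, because $d-|\Phi^+|$ is the sum of the degrees.

**Classical types.** Here we must choose which coordinates to count. Let $k\ge1$ be as in Lemma 4.2. In types $B$, $C$, $D$ it is the number of distinct values $y_i\ne\pm2$; denote their multiplicities by $n_i$.

We use the following facts. They are linear in $\nu$, and are checked on the averaged fundamental coweights. There $x_j$ is proportional to $\min(j,m)$ at the non-spin nodes, and to $\min(j,n-j,m)$ in type $A$.

- The $x_j$ increase along the non-spin nodes, and for $j\le n/2$ in type $A$.
- In each tower, $d\,x_i\ge\max\mathsf E_b$ for $i\in B_b$. Hence (a) and (b) need only be checked for maximal $J$.
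- In type $B$, we have $x_n\le1/n$.
- In type $D$, we have $x_{n-2}\le x_{n-1}+x_n\le2/n$ and $\min(x_{n-1},x_n)\ge1/(2n-2)$.

In types $B$, $C$, $D$, the differentials of $\chi_1,\dots,\chi_j$ on the stratum have the same span as the forms $\sum n_iy_i^l\,dy_i$ with $0\le l<j$. When $s_\pm\ne0$, we also have $d\log s_\pm^2=\sum n_i\,dy_i/(y_i\pm2)$. By Vandermonde's determinant, any $k$ functions consisting of some nonzero $s_\pm$ and an initial segment of the $\chi_j$ therefore have finite fibers on the stratum. These fibers have bounded size. So it suffices to count the values of such $k$ functions, block by block, with Lemma 5.3(1).

*Type $A_{n-1}$.* The stratum has $k+1$ distinct eigenvalues. The first $b$ blocks determine the power sums of exponents $\pm1,\dots,\pm b$. Together with the determinant, these cut out fibers of dimension $\max(0,k-2b)$, again by Vandermonde. We use $\lceil k/2\rceil$ blocks. If $k$ is odd, the last block varies on a curve.

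Thus a maximal $J$ carries the $k$ smallest $x_i$, and $x_J\le k/r$. We have $e(J)=k(k+3)/2$ and $u(\Psi)\ge k(2n-k-1)/2$. The sum of these is $dk/r$.

*Type $C_n$, and type $B_n$ with $s_+\ne0$.* Use the first $k$ nodes of the plain tower in type $C$, and of the tower of Lemma 5.2 in type $B$. The sum $x_J$ is convex in $k$. It is at most $1/n$ for $k=1$ and equals $1$ for $k=n$. So $x_J\le k/n$. We have $e(J)=k(k+1)$ and $u(\Psi)\ge n^2-(n-k)^2$. The sum of these is $dk/n$.

*Type $B_n$ with $s_+=0$, and type $D_n$ with $s_+=s_-=0$.* Some root takes the value $-1$, and there is a block of type $D$. The first $k$ nodes of the plain tower give $x_J\le k/(n-1)\le\theta(\Psi)$.

*Type $D_n$ with $s_+s_-\ne0$ and $k\ge2$.* Use the spin block and the nodes $1,\dots,k-2$. Convexity gives $x_J\le k/n$. We have $e(J)=n+k(k-1)$ and $u(\Psi)\ge n(n-1)-(n-k)^2$. The sum of these is $dk/n$.

*Type $D_n$, remaining cases.* Either exactly one of $s_\pm$ vanishes, or $k=1$ and $\Psi=A_{n-1}$. In both cases the spin block varies on a curve. Put $x_+=\max(x_{n-1},x_n)$.

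If $k=n-1$ or $x_+\le x_k$, use the spin block and the nodes $1,\dots,k-1$. Otherwise use the first $k$ nodes of the plain tower. Then $e(J)=k(k+1)$, and $x_J$ is at most the sum of the $k$ smallest of $x_1,\dots,x_{n-2},x_+$. Hence
$$x_J\le\frac k{n-1}\cdot\frac{2n-3}{2n-2}\le\frac{2k}{2n-1}.$$
Since $u(\Psi)\ge k(2n-1-k)$, this gives (b). It gives (a) by Lemma 4.2 when there is a block of type $D$. For $\Psi=A_{n-1}$, (4.1) gives $\theta(\Psi)\ge1/3$, which suffices because $n\ge4$. ∎

## 6. Proof of the main results

### 6.1. The contribution of one stable class

**Proposition 6.1.** *The terms of the sum in (2.1) which belong to the stable class of $\gamma$ in $M$ add up to*
$$\lesssim X\,N^{-u(\Psi_\gamma)}\prod_{v\mid\infty}\max_\Lambda\prod_{\alpha\in\Psi_\gamma^+}|\langle\Lambda,\alpha^\vee\rangle|.$$

*Proof.* We may assume that the term of $\gamma$ is nonzero. Let $\Sigma$ consist of $S_0$, $S_1$, the divisors of $\mathfrak n$, and the finite places where $|D^M(\gamma)|_v\ne1$. The number $D^M(\gamma)$ is bounded at infinity and integral outside $S_1$, and its denominator has norm $X^{O(1)}$. Hence $\prod_{v\in\Sigma}q_v\ll(XN)^{O(1)}$, and $O(1)^{|\Sigma|}\lesssim1$.

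Give $I(\mathbb A_F)$ its Tamagawa measure. By the product formula this is a fixed multiple of $L^*(I)^{-1}\prod_vL_v(I)\,|\omega_I|_v$. Here $L_v(I)$ is the Euler factor at $1$ of the Artin $L$-function of $X^*(I)$, taken to be $1$ at infinity, and $L^*(I)$ is its leading coefficient at $1$.

The splitting field of $X^*(I)$ has bounded degree and is unramified outside $\Sigma$. So $L^*(I)\lesssim1$ by the Brauer–Siegel theorem (see [ST, §6.7]). The volume of $\bar I(F_\infty)/A_M$ for $|\omega_I|_\infty$ depends only on $\Psi_\gamma\subset\Phi$, and so takes finitely many values.

The classes in the stable class are represented by the $M(F)$-orbits on $(M/I)(F)$. At most $|\ker^1(F,Z(\hat I))|$ of these orbits have the same localizations [Ko1]. The product of this number with the Tamagawa number of an inner form of $I$ is $|\pi_0(Z(\hat I)^\Gamma)|$ by [Ko2]. This is bounded by [ST, §8.4]. The number of orbits at infinity is also bounded.

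Insert $\prod_v|D^M(\gamma)|_v^{1/2}=1$. The sum is then
$$\lesssim|D^M(\gamma)|_\infty^{1/2}\,|\Theta_M(\gamma,\xi)|\prod_{v<\infty}\frac{L_v(M)}{L_v(I)}\,|D^M(\gamma)|_v^{1/2}\int_{(M/I)(F_v)}f_{v,M}(x\gamma x^{-1})\,dx,$$
with the largest value of $|\Theta_M|$ on the stable class understood.

Let $v\notin\Sigma$. Apply [Ko1, Proposition 7.1] to an unramified $z$-extension of $M$. It shows that $I$ is unramified and that the integrand is supported on one orbit of $K_v\cap M(F_v)$, with hyperspecial stabilizer. By Steinberg's formula for the orders of finite reductive groups, the factor at $v$ is $1+O(q_v^{-2})$.

For $v\in\Sigma$, combine Lemma 2.2 with Proposition 3.1. The factor is $\ll(1+\langle\rho,\lambda_v\rangle)^{O(1)}q_v^{\langle\rho,\lambda_v\rangle}$ if $v\in S_1$, and $\ll|\mathfrak n|_v^{u(\Psi_\gamma)}$ otherwise. Lemma 2.1 completes the proof. ∎

### 6.2. Proof of Theorem 1.1

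By Weyl's formula, $\dim\xi\asymp\prod_{v\mid\infty}e^{b_\Lambda(\Phi)}$, where $b_\Lambda(\alpha)=\log(1+|\langle\Lambda,\alpha^\vee\rangle|)$ is a gauge.

**The terms with $M=G$.** Every contributing class lies in $\mathcal C$. By Proposition 6.1 and the definition of $\theta$, its contribution to the right side of (2.1) is $\lesssim XN^{-u(\Psi_\gamma)}(\dim\xi)^{-\theta(\Psi_\gamma)}$. Proposition 5.1 with $Y=\dim\xi$ bounds the total by $\lesssim X\,\mathcal E(X/V)$.

**The terms with $M\ne G$.** Now $F=\mathbb Q$. The elliptic torus of $M(\mathbb R)$ arises from the compact torus of $G(\mathbb R)$ by Cayley transforms. Hence $\Phi_M$ is the set of roots orthogonal to a nonempty set of pairwise orthogonal roots.

Fix $\Lambda$, and fix cocharacters $\mu=(\mu_p)_{p\in S_1}$ as in Lemma 2.2(1). There are $\lesssim1$ choices. Consider the stable classes meeting the corresponding part of the support of $f_M$. Put
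$$s=\log N,\qquad b=b_\Lambda,\qquad a(\alpha)=\tfrac12\sum_{p\in S_1}|\langle\alpha,\mu_p\rangle|\log p .$$
Then $a$ is a gauge and $a(\Phi)\le\log X$.

The torus $M/M_{\rm der}$ has the same split rank over $\mathbb Q$ and over $\mathbb R$, so its rational points are discrete in its finite adelic points. The image of $\gamma$ lies in one coset of a fixed compact subgroup, so it takes $O(1)$ values. The map $M\to M_{\rm ad}\times M/M_{\rm der}$ is a central isogeny, so it has bounded fibers on stable classes. It therefore suffices to sum over stable classes of $M_{\rm ad}$.

Write $M_{\rm ad}=\prod\operatorname{Res}_{F_i/\mathbb Q}G_i$ with $G_i$ absolutely simple. Let $\Xi_i\subset\Phi_M$ be the root system of the $i$-th factor. Each $G_i$ satisfies our standing hypotheses. The image $\gamma_i$ of $\gamma$ satisfies (C1) and (C2) for the level $\mathfrak n\mathcal O_{F_i}$, with $e^{a(\Xi_i)}$ in place of $X$.

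Apply Proposition 5.1 to $G_i$ with $Y=e^{b(\Xi_i)}$, and add the term $\gamma_i=1$. Writing $\Psi_i=\Psi_\gamma\cap\Xi_i$, we obtain
$$\sum_{\gamma_i}N^{|\Psi_i^+|}e^{b(\Psi_i)}\lesssim N^{|\Xi_i^+|}\big(e^{b(\Xi_i)}+e^{a(\Xi_i)}N^{-d(\Xi_i)}\big)\le2e^{g(\Xi_i)}.$$
By Proposition 6.1, these classes contribute $\lesssim X\exp\big(g(\Phi_M)-s|\Phi^+|-b(\Phi)\big)$ to the right side of (2.1). By Lemma 4.4 this is $\lesssim X\,\mathcal E(X/V)$. Since $\|\tau_\lambda\|_2\ge X$, we have proved (1.1).

**The second bound.** The same reduction and the first assertion of Proposition 5.1 show that $\lesssim X$ stable classes contribute in all. By Proposition 6.1, each contributes $\lesssim X(N\,m(\xi))^{-C}$. ∎

### 6.3. Proof of Corollary 1.3

There are $O_\epsilon(q_v^{\kappa\epsilon})$ cocharacters $\mu$ with $\langle\rho,\mu\rangle\le\kappa$, and the $\tau_\mu$ are orthogonal. So (1) follows from Theorem 1.1.

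For (2), let $\phi$ have Satake transform $\psi$. Then $\|\phi\|_2\le\psi(1)$. Apply (1) and the convergence of the Plancherel measure to the Sato–Tate measure [ST, §5.2].

For (3), apply (1) to $\phi=\tau_\lambda*\tau_\lambda^*$. Here $q_v^\kappa=X^2$ and $\phi(1)=\deg\tau_\lambda$. Lemma 2.2 gives $\|\phi\|_2\ll X^{2+\epsilon}$. ∎

### 6.4. Proof of Proposition 1.2

Fix a place $v\nmid\mathfrak n$ where $K_v$ is hyperspecial.

(1) Let $N\to\infty$. Choose $\lambda$ at $v$ with $X^2\le V^{1+\eta}\ll X^2$, and put $\phi=\tau_\lambda*\tau_\lambda^*$. All multiplicities are nonnegative, so the trivial representation gives $\hat\mu_{\mathcal F}(\hat\phi)\ge X^4/V$.

On the other hand, $\|\phi\|_2\ll X^{2+\epsilon}$, and $\phi$ is a combination of $O(X^\epsilon)$ functions $\tau_\mu$ with $q_v^{\langle\rho,\mu\rangle}\le X^2\le V^{1+\eta}$. So one of them satisfies
$$\frac{|\hat\mu_{\mathcal F}(\hat\tau_\mu)|}{\|\tau_\mu\|_2}\gg\frac{X^{2-2\epsilon}}V.$$
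For small $\epsilon$ this tends to infinity.

(2) Let $\lambda$ tend to infinity in the coroot lattice at $v$. A one-dimensional $\pi\in\mathcal F$ has $\hat\tau_\lambda(\pi)=\deg\tau_\lambda$. Its cohomology lies in even degrees, and it is nonzero for the trivial representation. So these terms do not cancel.

For every other $\pi\in\mathcal F$, strong approximation shows that $\pi_v$ is infinite-dimensional. By the Howe–Moore theorem, $\hat\tau_\lambda(\pi)=o(\deg\tau_\lambda)$. Hence $|\hat\mu_{\mathcal F}(\hat\tau_\lambda)|\gg\deg\tau_\lambda/V$ for large $\lambda$. ∎
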